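\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=3cm, bottom=3cm, left=2.3cm, right=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\pp{{\bf P}}
\def\ee{{\bf E}}
\def\one{{\bf 1}}
\def\dd{{\rm d}}
\def\la{\langle}
\def\ra{\rangle}
\def\cC{{\cal C}}
\def\cG{{\cal G}}
\def\cN{{\cal N}}

\begin{document}
\title{Cover Times of Cauchy Random Walks:\\ an explicit limit law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.5cm}
\begin{abstract}
Limit laws for cover times have recently been obtained for two-dimensional walks.
They involve a random shift whose distribution is not known in closed form.
We solve the corresponding problem for one-dimensional walks with inverse-square jumps,
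and here the limit is explicit. After centring and scaling, the time needed to cover
a cycle converges in law to the sum of two independent Gumbel variables, which is
the Fyodorov--Bouchaud distribution. The proof represents the walk as the trace
of a chain with one additional state.
\end{abstract}
\noindent
{\large KEY WORDS}\hspace{0.2cm}
cover time, L\'evy flight, trace process, inverse local time, critical multiplicative chaos

\section{Introduction}
The starting point of this paper is the recent progress on cover times in two dimensions.
Limit laws were proved by Louidor \&\ Saglietti \cite{LS} for wired planar domains,
by Zhou \cite{Zhou} for the discrete torus, and by Dembo, Rosen \&\ Zeitouni \cite{DRZ2}
for Brownian motion on the torus, following the case of the binary tree \cite{CLS,DRZ1}.
The limits in this class of problems are randomly shifted Gumbel laws, and no formula
for the law of the shift seems to be known in any of these models.

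There is another basic walk with a logarithmic Green function: the walk on $\Z$
whose step probabilities decay like $c_*/x^2$. It separates transient
from recurrent L\'evy flights. Let $\tau_N$ be the number of steps it needs to
visit all points of $\Z_N=\Z/N\Z$. The leading order of $\tau_N$ is accessible
by the general Gaussian comparison in \cite{DLP,Zhai}. As far as we know, the next term,
the size of the fluctuations and their law have all been open. We make two contributions.

The first is the answer to these three questions:
\[
\frac{\pi^2c_*\,\tau_N}{N\log N}-\log N+\log\log N
\;\Longrightarrow\;
const+\mathfrak G_1+\mathfrak G_2,
\]
with independent standard Gumbel variables $\mathfrak G_1,\mathfrak G_2$.
This appears to be the first logarithmically correlated cover time with an explicit limit law.

The second is a proof which copes with jumps on all scales and needs no sharp
second moment estimate. We only calculate the conditional probability that one given
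point is the left end of a cluster of unvisited points. The constant in this probability
converges because cycles of different sizes have to give consistent answers.

The results are stated in Section 2 and proved in Section 3. Section 4 comments on
the assumptions, and the Appendix contains the potential theory. Before that,
we describe the background.

On tori of dimension at least three the cover time has Gumbel fluctuations \cite{Be},
and the same law is predicted for a wide range of transient search processes \cite{CBV}.
In two dimensions the leading order is due to \cite{DPRZ}, and the $\log\log$-correction
was first obtained in \cite{BK}. For Cauchy processes and walks, the closest work we know
concerns the leading order of the largest occupation times \cite{Da,CFR}.
The law of $\mathfrak G_1+\mathfrak G_2$ was predicted by Fyodorov \&\ Bouchaud \cite{FB}
for the maximum of the Gaussian free field on the circle. The formula for multiplicative
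chaos behind their prediction was proved by Remy \cite{Re}, and we use it as an input.

Several of our tools are borrowed. The coupling with a Gaussian field is the Ray--Knight
theorem of \cite{EKMRS}, which was brought to cover times in \cite{DLP}.
Barriers go back to \cite{Br}, and describing a local extremum by a bridge which stays
positive is familiar from \cite{BL}. Decoupling through excursion counts is the method
of \cite{DPRZ}, and conditioning on an unvisited point was studied in \cite{CPV}.
That the return from local time to real time removes the average of the field was
seen in \cite{CLS}. We also use Chen's approach to Poisson approximation \cite{Chen},
and Lindeberg's method for free energies as in \cite{Cha}.

\section{Results}
We need three objects: the walk, an extension of it, and a chaos measure.

First, let $p$ be a probability distribution on $\Z$ such that, for some $c_*>0$ and $\delta\in(0,1)$,
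\begin{equation}\label{ass}
p(x)=p(-x),\qquad p(x)=c_*x^{-2}+O(|x|^{-2-\delta}),\quad|x|\to\infty.
\end{equation}
Let $p_N$ be its image on $\Z_N$. Denote by $\tau_N$ the number of steps after which
the walk with step law $p_N$ has visited every point. The starting point is irrelevant.
We write $|x|$ for the distance to $0$ in $\Z_N$, and set
\[
n=\log N,\qquad\gamma=\sqrt2,\qquad\vartheta=1/(\pi^2c_*),\qquad\kappa=1/(8\pi^2).
\]

Second, add a state $\partial$, and consider the continuous-time chain on
$\Z_N\cup\{\partial\}$ with the symmetric jump rates
\[
q(x,y)=\vartheta p_N(y-x)-\kappa/N^2,\qquad q(x,\partial)=q(\partial,x)=\kappa/N.
\]
These are non-negative for large $N$, as every residue class meets $[N,2N)$.
The \emph{trace} of a chain on a set is obtained by deleting the time spent outside that set.
The trace of our chain on $\Z_N$ is exactly the $p_N$-walk run at rate $\vartheta$.

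Start at $\partial$, and let $L_t(x)$ be the time spent at $x$ when the time spent at
$\partial$ exceeds $t$. Then $L_t$ is the sum of the occupation fields $\ell$ of
a Poisson collection of excursions with intensity $t\nu$. Here
$\nu=(\kappa/N)\sum_xQ_x$, and $Q_x$ is the law of the chain started at $x\in\Z_N$ and
killed at $\partial$. Let $G(x,y)=Q_x[\ell(y)]$ be the Green function,
and $U_t=\{x\in\Z_N:L_t(x)=0\}$ the unvisited set.

Third, let $\Psi$ be the centred Gaussian field on $\R/2\pi\Z$ with covariance
$-\log|e^{{\rm i}\theta}-e^{{\rm i}\theta'}|$. Fix a smooth even probability density
$\varrho$ which is positive exactly on $(-1,1)$. Let $\Psi_\varepsilon$ be the convolution
of $\Psi$ with $\varrho(\cdot/\varepsilon)/\varepsilon$, and $\sigma_\varepsilon$ its variance.
\begin{fact}\label{fact}
As $\varepsilon\downarrow0$,
\[
\int_0^{2\pi}(\Psi_\varepsilon+\gamma\sigma_\varepsilon)\,
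e^{-\gamma\Psi_\varepsilon-\sigma_\varepsilon}\,\frac{\dd\theta}{2\pi}
\quad\mbox{and}\quad
\sqrt{\sigma_\varepsilon}\int_0^{2\pi}e^{-\gamma\Psi_\varepsilon-\sigma_\varepsilon}\,\frac{\dd\theta}{2\pi}
\]
converge in probability, the first to a random variable $Z\in(0,\infty)$ and the second to a
positive multiple of $Z$. Up to an additive constant, $\log Z$ is standard Gumbel.
\end{fact}
For the convergence see \cite{JSW} and \cite[Section 2]{Po}. For the law see
\cite[Theorem 1.1 and Section 1.1.1]{Re}, together with \cite[Section 3]{Po}.

From now on, fix $u\in\R$, let $N$ be large, and put
\[
t=n(n-\log n+u),\qquad a=\sqrt{2t},\qquad\alpha=a/n,\qquad L=L_t,\qquad U=U_t.
\]
So $\alpha\le\gamma$ and $\alpha=\gamma+O(n^{-1}\log n)$.
Constants $c,C>0$ may depend on $p,\varrho,u$ only. A quantity is \emph{negligible}
if it is $O(\exp(-n^c))$, and an event is negligible if its probability is.

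Scales are indexed by integers $1\le j\le n-2$. A \emph{weight of scale $j$} is a probability
vector $\rho$ supported by $\{|y|\le2e^j\}$ with $\rho\le Ce^{-j}$.
The main example is $\rho_j(y)$, proportional to $\varrho(e^{-j}y)$. Define
\[
X(\rho)=\sqrt{2\la\rho,L\ra},\qquad A_j=\{U\cap[-e^j,0)=\emptyset\},\qquad
\pp_0=\pp(\,\cdot\,|\,0\in U).
\]
The first lemma says that $A_j$ is essentially the event that a Brownian bridge stays positive.
\begin{lemma}\label{bridge}
Under $\pp_0$, the chain can be coupled with a standard Brownian bridge $\beta$ on $[0,n]$,
$\beta_0=\beta_n=0$, so that for all $j$ and all $s\ge1$:
\begin{itemize}
\item[(a)] $\pp_0(|X(\rho)-\alpha j-\beta_j|>s)\le Ce^{-cs}$, for every weight $\rho$ of scale $j$;
\item[(b)] $\pp_0(A_j,\ \beta_j\le-s)\le Ce^{-cs}$;
\item[(c)] $\pp_0(U\mbox{ meets }\{e^{j-1}<|y|\le e^j\},\ \beta_j\ge s)\le Cje^{-cs}$;
\item[(d)] $\pp_0(A_j)\ge cj^{-C}$, if $j\le n/4$.
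\end{itemize}
\end{lemma}

Except in the proof of this lemma, we take $s=n^{1/50}$. We also set
\[
I=\lfloor n-n^{1/4}\rfloor,\quad K=n-I,\quad\Delta_j=j^{1/100},\quad
O_j=\{y\in\Z_N:|y|>e^{j+\Delta_j}\}.
\]
With $\sigma=\la\rho_I,G\rho_I\ra$, the local times on scale $I$ are described by
\[
\xi_x=\frac{\la\rho_I(\cdot-x),L\ra-t}{a},\qquad z_x=\xi_x+\gamma\sigma,\qquad w_x=e^{-\gamma\xi_x-\sigma}.
\]
\begin{lemma}\label{decouple}
Let $j=I$ or $n^{1/4}\le j\le n^{1/2}$. There are a non-decreasing function
$H_j:\R\to[0,1]$ and a functional $\Xi_j$ of the chain with the following properties.
\begin{itemize}
\item[(a)] $\{|\Xi_j-\beta_j|>s\}$ is negligible under $\pp_0$.
\item[(b)] $\ee_0[\one_{A_j}\Phi]-\ee_0[H_j(\Xi_j)\Phi]$ is negligible, uniformly over all
$[0,1]$-valued functions $\Phi$ of $(\Xi_j,L|_{O_j})$.
\item[(c)] If $j\le n^{1/2}$, then $H_j$ depends on neither $N$ nor $u$.
\item[(d)] There is $\lambda$, with $\lambda a=\gamma+O(K/n)$, for which the probability measure
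$\pp^\lambda$ proportional to $e^{-\lambda\la\rho_I,L\ra}\pp$ satisfies the following.
The laws of $(\Xi_I,L|_{O_I})$ under $\pp_0$ and $\pp^\lambda$ have negligible total variation
distance, and $\{|\Xi_I-z_0|>s\}$ is negligible under both measures.
\end{itemize}
\end{lemma}
\begin{lemma}\label{linear}
There is $h_*\in(0,\infty)$, independent of $u$, such that, uniformly in $|z|\le\sqrt K\log n$,
\[
nH_I(z)=(h_*+o(1))\,z^++O(n^{1/20}).
\]
\end{lemma}

Because $H_I$ is asymptotically linear, the number of unvisited clusters is governed by
the first integral in Fact \ref{fact}. Let $F(z)=(z+\sqrt{1+z^2})/2$, so that $0\le F(z)-z^+\le1/2$, and
\[
W=\frac1N\sum_xF(z_x)w_x,\qquad S=\frac{\sqrt K}N\sum_xw_x,\qquad\bar\xi=\frac1N\sum_x\xi_x.
\]
\begin{lemma}\label{chaos}
As $N\to\infty$, $S$ is tight, and $(W,\bar\xi)$ converges in law to
$(Ze^{-\gamma\eta-1/\kappa},\eta)$, where $\eta$ is centred Gaussian with variance $1/\kappa$
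and independent of $Z$.
\end{lemma}

These four lemmas lead to our main result.
\begin{theorem}\label{main}
Assume (\ref{ass}). There is a constant $C_p\in\R$ such that, for every $x\in\R$,
\[
\lim_{N\to\infty}
\pp\Big(\frac{\pi^2c_*\,\tau_N}{N\log N}-\log N+\log\log N-C_p\le x\Big)
=\pp(\mathfrak G_1+\mathfrak G_2\le x)=2e^{-x/2}\,{\rm K}_1(2e^{-x/2}),
\]
where $\mathfrak G_1,\mathfrak G_2$ are independent standard Gumbel variables,
and ${\rm K}_1$ is the modified Bessel function of the second kind.
\end{theorem}

One example is $p(x)=1/(4x^2-1)$, $x\ne0$, which corresponds to the square root of the
discrete Laplacian. Another is the lattice version of Spitzer's representation \cite{Sp}
of the Cauchy process as the trace of planar Brownian motion on a line.
\begin{corollary}\label{cyl}
Start simple random walk on $\Z_N\times\Z$ at the origin. Let $\tau_N'$ be the number of returns
to the circle $\Z_N\times\{0\}$ needed to visit all points of this circle. Then
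$\pi\tau_N'/(2N\log N)-\log N+\log\log N$ converges in law to
$\mathfrak G_1+\mathfrak G_2$ plus a constant.
\end{corollary}

\section{Proofs}
We begin with some formulas used throughout. Given $V\subseteq U$, where $V\subseteq\Z_N$ may be empty,
the excursions are Poisson with intensity $t\nu$ restricted to paths avoiding $V$.
Call this conditional law $\pp_V$. Let $h_V(x)$ be the $Q_x$-probability of avoiding $V$,
and $G^V$ the Green function with additional killing on $V$. In block matrix notation,
\begin{equation}\label{schur}
h_V=1-G_{\cdot V}G_{VV}^{-1}1,\qquad G^V=G-G_{\cdot V}G_{VV}^{-1}G_{V\cdot},\qquad
\pp(V\subseteq U)=e^{-t\la1,G_{VV}^{-1}1\ra}.
\end{equation}
For a vector $\rho\ge0$, the operator $\cG_Vf=G^V(\rho f)$ is non-negative definite on $L^2(\rho)$.
Denote its norm by $\Lambda$. Since $(\kappa/N)\sum_xG^V(x,\cdot)=h_V$, Kac's moment formula gives
\begin{equation}\label{kac}
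\nu\big[\la\rho,\ell\ra^m;\ \ell|_V=0\big]=m!\,\la h_V,\cG_V^{m-1}h_V\ra_\rho,\quad m\ge1,
\end{equation}
and therefore
\begin{equation}\label{laplace}
\ee_V\,e^{-\lambda\la\rho,L\ra}=\exp\big(-t\lambda\la h_V,(1+\lambda\cG_V)^{-1}h_V\ra_\rho\big),
\quad\lambda>-1/\Lambda.
\end{equation}
Let $\rho$ be a probability vector. For $V=\emptyset$ and $\lambda>0$, the inner product in
(\ref{laplace}) is at least $1/(1+\lambda\la\rho,G\rho\ra)$, by Jensen's inequality.
For $\lambda<0$ it is at most $\|h_V\|_\rho^2/(1+\lambda\Lambda)$. Optimising Chernoff's bound yields
\begin{equation}\label{chernoff}
\pp(X(\rho)\le a-b)\le e^{-b^2/(2\la\rho,G\rho\ra)},\qquad
\pp_V(X(\rho)\ge a\|h_V\|_\rho+b)\le e^{-b^2/(2\Lambda)},\qquad b\ge0.
\end{equation}

Now let $\rho$ be a weight of scale $j$, and write $k=n-j$. By Lemma A.1,
\begin{equation}\label{flat}
\|G(\cdot,y)-k\|_\rho\le C,\quad|y|\le2e^j.
\end{equation}
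In particular $\sigma=K+O(1)$. Expanding (\ref{laplace}) with $V=\emptyset$ and $\Lambda\le K+C$, we get
\begin{equation}\label{mgf}
\log\ee\,e^{-r\xi_0}=r^2\sigma/2+O(K^2/n),\quad|r|\le3.
\end{equation}
Consequently, whenever $\lambda a=\gamma+O(K/n)$,
\begin{equation}\label{subgauss}
\ee[w_0e^{rz_0}]+\ee^\lambda[e^{rz_0}]\le Ce^{r^2K/2},\quad|r|\le1,
\end{equation}
and $\dd\pp^\lambda/\dd\pp=w_0\exp(-(\lambda a-\gamma)z_0+o(1))$. Hence, uniformly,
\begin{equation}\label{density}
\dd\pp^\lambda/\dd\pp=(1+o(1))\,w_0\quad\mbox{on }\{|z_0|\le\sqrt K\log n\}.
\end{equation}

\begin{proof}[Proof of \textbf{Lemma \ref{bridge}}]
(a) Let $\psi$ be centred Gaussian with covariance $G$. Then
$\varphi=\psi-G(\cdot,0)\psi(0)/G(0,0)$ has covariance $G^{\{0\}}$. Put $h=h_{\{0\}}$.
Comparing (\ref{laplace}) with the Laplace transform of a squared Gaussian vector gives
the Ray--Knight identity of \cite{EKMRS}: under $\pp_0$, there is a coupling with
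\[
2L+\varphi'^{\,2}=(\varphi+ah)^2,
\]
where $\varphi'$ has the law of $\varphi$ and is independent of $L$.

On the support of $\rho$, the variance of $\varphi(y)$ is at most $2(G(0,0)-G(y,0))\le Cj$.
Thus $\|\varphi\|_\rho^2+\|\varphi'\|_\rho^2\le Cjs$, except with probability $Ce^{-s}$.
Also $\|ah-\alpha j\|_\rho\le C$, by (\ref{flat}). So $Y=\la\rho,\varphi+ah\ra$ satisfies
\[
Y=\alpha j+\la\rho,\varphi\ra+O(1),\qquad|X(\rho)^2-Y^2|\le Cjs,
\]
with the same exception. If $s\le j$, then $Y\ge j$ except with probability $Ce^{-cj}$.
If $s>j$, then $|X(\rho)-|Y||\le Cs$, and $Y\ge-s$ except with probability $Ce^{-cs}$.
In both cases $|X(\rho)-Y|\le Cs$, except with probability $Ce^{-cs}$.

It remains to compare $\la\rho,\varphi\ra$ with a bridge. Let $\psi_k$ be the contribution of
the Fourier modes $|m|\le e^k$ to $\psi(0)$. These variables have independent increments,
and by Lemma A.1 their variances are $k+O(1)$. So they, and $\psi(0)$, can be realised as
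the values of one Brownian motion $B$ at deterministic times $k+O(1)$ and $n+O(1)$, respectively.
We have $|\hat\rho(m)-1|\le C|m|e^{-k}$ and $\sum_m|\hat\rho(m)|^2=N\sum_y\rho(y)^2\le Ce^k$. Hence
\[
{\rm Var}(\la\rho,\psi\ra-\psi_k)\le C\sum_{0<|m|\le e^k}|m|e^{-2k}
+Ce^{-k}\sum_{|m|>e^k}|\hat\rho(m)|^2\le C.
\]
Moreover $\la\rho,G(\cdot,0)\ra/G(0,0)=k/n+O(1/n)$. Set $\beta_r=B_{n-r}-(1-r/n)B_n$.
Then $\la\rho,\varphi\ra-\beta_j$ is a sum of boundedly many centred Gaussian variables
of bounded variance, and (a) follows.

(b) The events $E_y=\{y\in U,\ U\cap[y-e^j,y)=\emptyset\}$, $0\le y\le e^j$, are disjoint.
Shift $y$ to the origin, and apply (a) to the shifted weight $\rho_j(\cdot+y)$. This gives
\[
\pp(E_y,\ X(\rho_j)\le\alpha j-s/2)\ge\pp(0\in U)\big(\pp_0(A_j,\,\beta_j\le-s)-Ce^{-cs}\big).
\]
Here $\pp(0\in U)=e^{-t/G(0,0)}\ge ce^{-\alpha^2n/2}$. Apply (\ref{chernoff}) with $b=\alpha k+s/2$,
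and use
\begin{equation}\label{tangent}
b^2/(2v)\ge\alpha b-\alpha^2v/2,\quad v>0.
\end{equation}
It follows that the sum over $y$ of the left-hand sides is at most $Ce^{-\alpha^2k/2-\alpha s/2}$.
Therefore
\[
\pp_0(A_j,\,\beta_j\le-s)\le Ce^{-cs}+Ce^{-j+\alpha^2j/2-\alpha s/2},
\]
which proves (b), as $\alpha^2\le2$.

(c) We may assume that $s$ exceeds a large constant. Let $e^{j-1}<|y|\le e^j$ and $V=\{0,y\}$. Put
$\Sigma=G(\cdot,0)+G(\cdot,y)$ and $g=\Sigma(0)=n+k+O(1)$. By (\ref{schur}),
\begin{equation}\label{pair}
\pp_0(y\in U)=\exp\Big(-\frac{2t}g+\frac t{G(0,0)}\Big)\le C\exp\Big(-\frac{\alpha^2nj}{2(n+k)}\Big).
\end{equation}
Also $h_V=1-\Sigma/g$, and $G^V\le G-\Sigma\otimes\Sigma/(2g)$ as quadratic forms.
For $\rho=\rho_j$, (\ref{flat}) thus gives
\[
a\|h_V\|_\rho=\frac{\alpha nj}{n+k}+O(1),\qquad
\Lambda\le k-\frac{2k^2}{n+k}+C=\frac{kj}{n+k}+C.
\]
Using (\ref{chernoff}) and (\ref{tangent}) with $b=\alpha kj/(n+k)+s/2-C$, we obtain
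\[
\pp_V(X(\rho_j)\ge\alpha j+s/2)\le C\exp\Big(-\frac{\alpha^2kj}{2(n+k)}-\frac{\alpha s}2\Big).
\]
Multiply by (\ref{pair}) and sum over $y$. The result is at most $Ce^{j(1-\alpha^2/2)-\alpha s/2}$,
and $j(1-\alpha^2/2)=j(\log n-u)/n\le\log j+C$. Together with (a), this proves (c).

(d) Let $2^i\le n/4$. With probability at least $c$, the bridge exceeds $2^{i/4}$ throughout
$[2^i,2^{i+1}]$. By (c), there is $i_0$ such that, for $i\ge i_0$, the set $U$ misses
$\{2^i<\log|y|\le2^{i+1}\}$ with $\pp_0$-probability at least $c/2$.
For each of the boundedly many remaining $y\ne0$ near the origin, $\pp_0(y\notin U)\ge c$.
This follows from the equality in (\ref{pair}) and $G(0,0)-G(0,y)\ge1/(2\vartheta)$.
All these events are increasing in the Poisson process, and $O(1+\log j)$ of them imply $A_j$.
The Harris inequality \cite[Theorem 20.4]{LP} gives (d).
\end{proof}

\begin{proof}[Proof of \textbf{Lemma \ref{decouple}}]
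Write $\Delta=\Delta_j$, $D=\{|x|\le e^j\}$ and $O=O_j\cup\{\partial\}$. We use the notation
$\tilde q,e,\cC,\Gamma$ of Lemma A.2 for the trace on $D\cup O$.
Let $\cN$ be the number of jumps of this trace from $O$ to $D$, up to time $t$ at $\partial$.

\emph{Step 1: independent sojourns.}
Modify the trace by replacing the rates between $x\in D$ and $y\in O$, in both directions,
by $e(x)e(y)/\cC$. No total jump rate changes. Run excursions of the two chains together until
they first disagree. Under $\nu$, every site has mean occupation time one. So, by Lemma A.2,
the two excursion measures differ by at most $Ce^{-\Delta/9}$ in total variation.

Both $\pp_0$ and $\pp^\lambda$ are Poisson laws. Their intensities arise from $t\nu$ by
multiplication with a function bounded by one, namely $\one_{\{\ell(0)=0\}}$ or
$e^{-\lambda\la\rho_I,\ell\ra}$. Under either law, the modification therefore changes the
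distribution of $(\cN,L|_{D\cup O_j})$ by at most $Cte^{-\Delta/9}$, which is negligible.
We may thus work with the modified chain.

For this chain, the entrance point into $D$ is independent of the past, and so is the
entrance point into $O$. Hence $L|_D$ is the sum of the first $\cN$ terms of an i.i.d.\ sequence
of sojourns, independent of $(\cN,L|_{O_j})$. The law $\Pi$ of one sojourn is that of $\ell|_D$
for the original chain, started from $e|_D/\cC$ and stopped in $O$.

This structure persists under $\pp_0$. There $\Pi$ is conditioned on $\ell(0)=0$, and the law of
$(\cN,L|_{O_j})$ is reweighted by $\Pi(\ell(0)=0)^{\cN}$. It also persists under $\pp^\lambda$.
With $Y=\la\rho_j,\ell\ra$, the law $\Pi$ is then tilted by $e^{-\lambda Y}$, and the reweighting
factor is $\Pi[e^{-\lambda Y}]^{\cN}$.

\emph{Step 2: one sojourn.}
Lemma A.2 and Kac's formula give
\[
\Pi[Y]=1/\cC=\Delta+O(1),\qquad\Pi[Y^m]\le m!\,(C\Delta)^m,\qquad
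\Pi(\ell(0)>0)=\frac1{\cC\,\Gamma(0,0)}=O(\Delta/j),
\]
\[
\Pi[Y;\,\ell(0)=0]=\cC^{-1}\big\|1-\Gamma(\cdot,0)/\Gamma(0,0)\big\|_{\rho_j}^2=\cC^{-1}(1+O(\Delta/j)).
\]
For $j=I$, choose $\lambda$ so that $\Pi[e^{-\lambda Y}]=\Pi(\ell(0)=0)$.
Since $1-\Pi[e^{-\lambda Y}]=\lambda/\cC+O(\lambda^2\Delta^2)$, this is possible with
$\lambda=(1+O(\Delta/n))/\Gamma(0,0)$. Then $\lambda a=\gamma+O(K/n)$, and the two reweighting
factors coincide. Under both tilted sojourn laws, $Y$ has a mean of the form
$\mu=\cC^{-1}(1+O(\Delta/j))$, and the moment bounds remain valid.

By Bernstein's inequality, given $\cN$, we have
$|\la\rho_j,L\ra-\mu\cN|\le C\Delta(\sqrt{\cN r}+r)$ except with probability $2e^{-r}$.
This implies $|X(\rho_j)-\sqrt{2\mu\cN}|\le C\sqrt{\Delta r}$. Take $r=n^{1/100}$.
The event $\{X(\rho_j)>2j\}$ is negligible, by Lemma \ref{bridge}(a) under $\pp_0$, and by
(\ref{subgauss}) under $\pp^\lambda$. Outside a negligible event we therefore have
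\begin{equation}\label{count}
X(\rho_j)=\sqrt{2\cN/\cC}+O(n^{1/100}).
\end{equation}

\emph{Step 3: the case $j=I$.}
Put $\Xi_I=\sqrt{2\cN/\cC}-\alpha I$. Let $H_I(z)$ be the probability that
$\lfloor\cC((\alpha I+z)^+)^2/2\rfloor$ independent sojourns, each conditioned on $\ell(0)=0$,
cover $[-e^I,0)$. Step 1 gives (b) and the first claim in (d).
Part (a) follows from (\ref{count}) and Lemma \ref{bridge}(a).
Finally, $\xi_0=O(K)$ outside a negligible event, again by Lemma \ref{bridge}(a) or (\ref{subgauss}).
In that case
\[
X(\rho_I)-\alpha I=\sqrt{a^2+2a\xi_0}-a+\alpha K=z_0+O(1),
\]
which completes (d).

\emph{Step 4: the case $j\le n^{1/2}$.}
Define $\cC_\Z$ and $\Pi_\Z$ like $\cC$ and $\Pi$, but for the rate-$\vartheta$ walk on $\Z$.
Collapse the complement of $\{|x|\le e^{j+\Delta}\}$ to one state. The jump rates of this walk
and of our chain then differ by $O(1/N)$ in total at each site. The mean exit time is
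$O(e^{j+\Delta})$, see the proof of Lemma A.2. So the exit paths can be coupled with failure
probability $O(e^{j+\Delta}/N)$, and each $e(x)$ changes by at most the same order.
Hence $\cC\Pi$ and $\cC_\Z\Pi_\Z$ differ by $O(e^{2(j+\Delta)}/N)=O(N^{-1/2})$ in total variation.

By (\ref{count}), $\cN\le Cj^2$ outside a negligible event. Also $(\gamma-\alpha)j=o(1)$.
We may therefore use the definitions of Step 3 with $j,\cC_\Z,\Pi_\Z,\gamma$ in place of
$I,\cC,\Pi,\alpha$. Then (a) and (b) hold as before, and (c) holds by construction.
\end{proof}

\begin{proof}[Proof of \textbf{Lemma \ref{linear}}]
Fix an integer $J\in[n^{1/4},n^{1/2}]$. Let $B_J$ be centred Gaussian with variance $J$, and set
\[
f(J)=\ee[B_J^+H_J(B_J)].
\]
By Lemma \ref{decouple}(c), $f(J)$ does not depend on $N$ or $u$.
In this proof, $\simeq$ means equality up to a negligible term.

\emph{Step 1: a Brownian calculation.}
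For $|b|\le5s$ and $|v|\le2\sqrt K\log n$, we claim that
\begin{equation}\label{ballot}
\ee_0\Big[H_J(\beta_J+b);\ \min_{[J,I]}\beta\ge-b\ \Big|\ \beta_I=v\Big]
\simeq\frac2n\,(v+b)^+f(J)\,(1+O(n^{-c})).
\end{equation}
Given $\beta_I=v$, the variable $\beta_J+b$ is Gaussian with mean $b+vJ/I$ and variance $J(1-J/I)$.
Values $x$ with $|x|>\sqrt J\,n^{1/100}$ make a negligible contribution to both sides.
At all other $x$, its density is $1+O(n^{-c})$ times that of $B_J$. Given also $\beta_J+b=x$,
the reflection principle shows that the barrier event has probability
\[
1-\exp\Big(-\frac{2x^+(v+b)^+}{I-J}\Big)=\frac2n\,x^+(v+b)^+(1+O(n^{-c})).
\]
This proves (\ref{ballot}). The same comparison of densities and Lemma \ref{decouple} show that
$\pp_0(A_J)\le2\,\ee H_J(B_J)$, up to a negligible term. As $H_J$ is non-decreasing,
Lemma \ref{bridge}(d) yields
\begin{equation}\label{apriori}
f(J)\ge\ee[B_J^+]\;\ee[H_J(B_J)]\ge n^{-C}.
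\end{equation}

\emph{Step 2: from scale $J$ to scale $I$.}
Let $\rho_j^*$ be uniform on $\{e^{j-1}<|y|\le e^j\}$, and put $\beta_j^*=X(\rho_j^*)-\alpha j$.
For $j\ge J+\Delta_J+1$, this is a function of $L|_{O_J}$. Let $\Omega_0$ be the event on which:
\begin{itemize}
\item $|\beta_j^*-\beta_j|\le s$ for all $j$, and none of the events in Lemma \ref{bridge}(b),(c) occurs;
\item $|\Xi_J-\beta_J|$, $|\Xi_I-\beta_I|$ and $|\Xi_I-z_0|$ are at most $s$;
\item $\beta$ oscillates by at most $s$ on every interval of length $2n^{1/100}$.
\end{itemize}
Its complement is negligible under $\pp_0$.

Let $d=n^{1/20}$, $|z|\le\sqrt K\log n+d$, and $E=\{z\le\Xi_I\le z+d\}$. Define
\[
E^*(b)=\{\beta_j^*\ge-b\mbox{ for }J+\Delta_J+1\le j\le I\}\cap\{z-b\le\beta_I^*\le z+d+b\}.
\]
On $\Omega_0$, we have
\[
A_J\cap E^*(-3s)\ \subseteq\ A_I\cap E\ \subseteq\ A_J\cap E^*(3s).
\]
Use Lemma \ref{decouple}(b) to replace $\one_{A_J}$ by $H_J(\Xi_J)$, and $\one_{A_I}$ by $H_I(\Xi_I)$.
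Then use $\Omega_0$ again to return to $\beta$. Up to negligible terms, $\ee_0[H_I(\Xi_I);E]$ lies between
the values at $b=-5s$ and $b=5s$ of
\[
\ee_0\Big[H_J(\beta_J+b);\ \min_{[J,I]}\beta\ge-b,\ z-b\le\beta_I\le z+d+b\Big].
\]
The variance of $\beta_I$ is $K(1-K/n)$. So, for both values of $b$, the probability of
$\{z-b\le\beta_I\le z+d+b\}$ is $(1+O(s/d))\pp_0(E)$, and $\pp_0(E)\ge e^{-C\log^2n}$.
Negligible terms remain negligible after division by $\pp_0(E)$. Thus (\ref{ballot}) evaluates
$\ee_0[H_I(\Xi_I)\,|\,E]$. By monotonicity, $H_I(z)$ lies between these conditional expectations
for the windows $[z-d,z]$ and $[z,z+d]$. We conclude that
\begin{equation}\label{transfer}
nH_I(z)\simeq2f(J)\,(1+O(n^{-c}))\,(z^++O(d)),\quad|z|\le\sqrt K\log n.
\end{equation}

\emph{Step 3: convergence of $f$.}
The left-hand side of (\ref{transfer}) does not involve $J$. Taking $z=\sqrt K$, and using
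(\ref{apriori}), we see that $f(J')/f(J)=1+O(n^{-c})$ for all integers $J,J'\in[n^{1/4},n^{1/2}]$.
Given a large $J$, we are free to choose $N=\lceil\exp(J^3)\rceil$. This gives
\[
|\log f(J')-\log f(J)|\le CJ^{-c},\quad J\le J'\le2J.
\]
These bounds are summable along dyadic $J$, so $f$ has a limit in $(0,\infty)$.
The lemma follows from (\ref{transfer}), with $h_*=2\lim f$.
\end{proof}

\begin{proof}[Proof of \textbf{Lemma \ref{chaos}}]
\emph{Step 1: replacing $\xi$ by a Gaussian vector.}
The vector $\xi$ is the compensated Poisson sum, with intensity $t\nu$, of the vectors
$v_x=\la\rho_I(\cdot-x),\ell\ra/a\ge0$. By (\ref{kac}), it has the covariance of $\rho_I*\psi$,
with $\psi$ as in the proof of Lemma \ref{bridge}. Regard $W,S,\bar\xi$ as functions of $\xi$,
and let $\Phi=\chi(\log W,\log S,\bar\xi)$ with $\chi\in C_b^3(\R^3)$.

The first three derivatives of $\log F(z)={\rm arsinh}\,z-\log2$ are bounded.
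So, for $m\le3$ and $0\le r\le1$, the $m$-th derivative of $r\mapsto\log W(\xi+rv)$ is
bounded by $C\la\mu_r,v^m\ra$. Here $\mu_r$ is the probability vector proportional to the
summands of $W(\xi+rv)$. By Jensen's inequality, and since increasing functions of $v$ are
positively correlated,
\[
\la\mu_r,v^3\ra\le\frac{\la\mu_0,v^3e^{Cv}\ra}{\la\mu_0,e^{-Cv}\ra}
\le\la\mu_0,v^3e^{Cv}\ra\la\mu_0,e^{Cv}\ra\le\la\mu_0,v^3e^{2Cv}\ra.
\]
The same applies to $S$, and $\bar\xi$ is linear. Hence
$|\partial_r^3\Phi(\xi+rv)|\le C\la\mu,v^3e^{Cv}\ra$, for a probability vector $\mu$
which depends on $\xi$ but not on $v$. By (\ref{kac}), $\nu[v_x^3e^{Cv_x}]\le CK^2/a^3$ for every $x$.

For $0\le t'\le t$, let $\xi^{t'}$ be a compensated sum with intensity $t'\nu$, plus an independent
copy of $\sqrt{1-t'/t}\,\rho_I*\psi$. Then
\[
\frac{\dd}{\dd t'}\ee\,\Phi(\xi^{t'})=
\ee\int\Big(\Phi(\xi^{t'}+v)-\Phi(\xi^{t'})-D\Phi(\xi^{t'})v-\tfrac12D^2\Phi(\xi^{t'})(v,v)\Big)\dd\nu.
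\]
Taylor's formula gives $|\ee\,\Phi(\xi)-\ee\,\Phi(\rho_I*\psi)|\le CtK^2/a^3\le CK^2/n\to0$.
It therefore suffices to prove the lemma with $\rho_I*\psi$ in place of $\xi$.

\emph{Step 2: the Gaussian case.}
The average of $\rho_I*\psi$ is the zero mode $\eta$ of $\psi$, which has variance $1/\kappa$.
Build the other modes of $\psi$, and those of $\Psi$, from the same standard Gaussian variables.
Their variances are $g_m$, see Lemma A.1, and $1/(2|m|)$, respectively.
Let $\varepsilon=2\pi e^{-K}=N^{-o(1)}$. By Poisson summation,
$\hat\rho_I(m)=\hat\varrho(\varepsilon m)+O(N^{-2})$ for $|m|\le N/2$, and $\hat\varrho$ decays rapidly.
Summing the absolute differences of the Fourier terms gives
\[
\ee\sup_{x,\ |\theta-2\pi x/N|\le2\pi/N}|\rho_I*\psi(x)-\eta-\Psi_\varepsilon(\theta)|\le CN^{-c},
\qquad\sigma=\sigma_\varepsilon+1/\kappa+O(N^{-c}).
\]
Both $\log W$ and $\log S$ are Lipschitz in $\sigma$, and in $\xi$ for the uniform norm.
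So $S$ is tight, by Fact \ref{fact}. Moreover, with $z=\Psi_\varepsilon+\gamma\sigma_\varepsilon$,
we may replace $W$ by
\[
e^{-\gamma\eta-1/\kappa}\int_0^{2\pi}F(z+\eta+\gamma/\kappa)\,
e^{-\gamma\Psi_\varepsilon-\sigma_\varepsilon}\,\frac{\dd\theta}{2\pi}.
\]
Here $|F(z+\eta+\gamma/\kappa)-z|\le C+|\eta|+z^-$. On an arc of length $\varepsilon$, the expected
supremum of $-\Psi_\varepsilon$ is bounded, because $\Psi_\varepsilon'$ has variance
$O(\varepsilon^{-2})$. By the Borell--TIS inequality, $z^-$ exceeds $K^{1/4}$ somewhere on that arc with
probability at most $C\exp(-K-\gamma K^{1/4})$. Summing over $O(e^K)$ arcs shows that
$\sup z^-\le K^{1/4}$ with probability tending to one.
By the second limit in Fact \ref{fact}, we may thus replace $F(z+\eta+\gamma/\kappa)$ by $z$.
The first limit then completes the proof.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{main}}]
By (\ref{schur}) and Lemma A.1,
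\begin{equation}\label{first}
N\pp(0\in U)=(1+o(1))\,ne^{g_*-u}.
\end{equation}
Put $\Theta=h_*e^{g_*-u}$, $\zeta=n^{1/10}$ and $\Delta=\Delta_I$. Note that
$\Delta\ll s\ll\zeta\ll\sqrt K$. Call $x$ a \emph{leader} if
\[
x\in U,\qquad U\cap[x-e^I,x)=\emptyset,\qquad z_x\ge\zeta,
\]
and let $M$ be the number of leaders. We keep $\Omega_0$ and $\beta_j^*$ from the proof of Lemma \ref{linear}.

\emph{Step 1: $\pp(U\ne\emptyset,\ M=0)\to0$.}
By (\ref{first}), $|U|\le n^2$ with probability tending to one. If $1\le|U|\le n^2$, then some
$x\in U$ has no point of $U$ within distance $e^{j_*}$ to its left, where $j_*=\lfloor n-3\log n\rfloor$.
If also $M=0$, then $z_x<\zeta$. So it suffices to show that $n\pp_0(A_{j_*},\,z_0<\zeta)\to0$.

On $\Omega_0$, this event implies $A_I$, $\Xi_I\le2\zeta$, and $\beta_j^*\ge-2s$ for
$I+\Delta+1\le j\le j_*$. By Lemmas \ref{decouple}(b) and \ref{linear}, and the reflection principle,
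\[
n\pp_0(A_{j_*},\,z_0<\zeta)\le nH_I(2\zeta)\,
\pp_0\Big(\beta_I\le3\zeta,\ \min_{[I,n]}\beta\ge-5s\Big)+o(1)
\le C\zeta\,\frac{s\zeta^2}{K^{3/2}}+o(1).
\]
This tends to zero, because $3/10+1/50<3/8$.

\emph{Step 2: an interpolation.} Define
\[
W^*=\frac1N\sum_xF(z_x)w_x\one_{\{z_x\ge\zeta\}},\qquad
S^*=\frac1N\sum_x(F(z_x)+\sqrt K)\,w_x\one_{\{z_x\ge\zeta/2\}}.
\]
By Lemma \ref{chaos}, $S^*\le W+S$ is tight, and $0\le W-W^*\le F(\zeta)S/\sqrt K\to0$ in probability.
Since $w_x=e^{\sigma-\gamma z_x}$,
\begin{equation}\label{summand}
(F(z_x)+\sqrt K)\,w_x\one_{\{z_x\ge\zeta/2\}}\le e^{K-\zeta/2}.
\end{equation}
Fix $\varepsilon>0$ and a Lipschitz function $\chi:\R\to[0,1]$. For $v\in[0,1]$, with $0^0=1$, let
\[
R=\exp(-v\Theta W^*-\varepsilon S^*)\,\chi(\bar\xi),\qquad\Upsilon(v)=\ee[v^MR].
\]
We claim that, uniformly in $v\in(0,1)$,
\begin{equation}\label{stein}
\Upsilon'(v)=\ee[Mv^{M-1}R]-\Theta\,\ee[W^*v^MR]\longrightarrow0.
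\end{equation}

Let $M',W',S',\bar\xi'$ be obtained from $M,W^*,S^*,\bar\xi$ by omitting all $x$ with
$|x|\le3e^{I+\Delta}$. Then
\[
\Phi=v^{M'}\exp(-v\Theta W'-\varepsilon S')\,\chi(\bar\xi')
\]
is a function of $L|_{O_I}$. The omitted sites form a fraction $O(e^{\Delta-K})$ of the cycle.
By (\ref{summand}), $W^*-W'$ and $S^*-S'$ are thus at most $Ce^{\Delta-\zeta/2}$, which is negligible.
Furthermore $\ee_0L(x)\le\ee L(x)=t$, so that, using (\ref{first}),
\[
\ee|\bar\xi-\bar\xi'|+\ee_0|\bar\xi-\bar\xi'|+\pp(M\ne M')\le Cne^{\Delta-K}.
\]
This bound stays negligible after multiplication by (\ref{summand}). Also $\ee[F(z_0)w_0]\le C\sqrt K$,
by (\ref{subgauss}). Translation invariance therefore gives
\begin{equation}\label{secondterm}
\ee[W^*v^MR]=\ee[F(z_0)w_0\one_{\{z_0\ge\zeta\}}\Phi]+o(1).
\end{equation}

Next, suppose that $0$ is a leader and $\Omega_0$ occurs. Then $\beta_j\ge\zeta-3s\ge s$ for
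$I\le j\le I+\Delta+3$. Hence $U$ misses $\{e^I<|y|\le3e^{I+\Delta}\}$.
Distinct leaders are more than $e^I$ apart, so $M-1=M'$. It follows that
\[
\ee[Mv^{M-1}R]=N\pp(0\in U)\,\ee_0[\one_{A_I}\one_{\{z_0\ge\zeta\}}\Phi]+o(1).
\]
By Lemma \ref{decouple}(b),(d), up to $o(1)$ this lies between the two numbers
\[
N\pp(0\in U)\,\ee^\lambda[H_I(\Xi_I)\one_{\{\Xi_I\ge\zeta\pm s\}}\Phi].
\]
By (\ref{subgauss}), the event $\{|z_0|>\frac12\sqrt K\log n\}$ contributes $o(1)$, both here and in
(\ref{secondterm}). Off this event, and when $|\Xi_I-z_0|\le s$, Lemma \ref{linear} and (\ref{first}) give
\[
N\pp(0\in U)H_I(\Xi_I)\one_{\{\Xi_I\ge\zeta\pm s\}}
=\Theta F(z_0)\one_{\{z_0\ge\zeta\}}+o(1)\,(F(z_0)+\sqrt K)\one_{\{z_0\ge\zeta/2\}},
\]
with a deterministic bound on the $o(1)$. Now change measure by (\ref{density}), and compare with
(\ref{secondterm}). We obtain
\[
|\Upsilon'(v)|\le o(1)\Big(1+\ee\big[(F(z_0)+\sqrt K)w_0\one_{\{z_0\ge\zeta/2\}}e^{-\varepsilon S'}\big]\Big)
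\le o(1)\big(1+2\,\ee[S^*e^{-\varepsilon S^*}]\big).
\]
As $S^*e^{-\varepsilon S^*}\le1/\varepsilon$, this proves (\ref{stein}).

Hence $\Upsilon(0)-\Upsilon(1)\to0$. Let $\varepsilon\downarrow0$ after $N\to\infty$, using the
tightness of $S^*$. Step 1 and Lemma \ref{chaos} then show that, for every $u\in\R$,
\begin{equation}\label{localtime}
\ee[\one_{\{U=\emptyset\}}\chi(\bar\xi)]\longrightarrow
\ee\big[\exp(-c_1Ze^{-u-\gamma\eta})\,\chi(\eta)\big],\qquad c_1=h_*e^{g_*-1/\kappa}.
\end{equation}

\emph{Step 3: back to the clock of the walk.}
Write $t(u)=n(n-\log n+u)$, and define $u_N$ by $t(u_N)=\inf\{t':U_{t'}=\emptyset\}$.
Let $T_{t'}=\sum_xL_{t'}(x)$. The cover time $\tau^c$ of the trace on $\Z_N$ satisfies
$T_{t(u_N)-}\le\tau^c\le T_{t(u_N)}$.

The process $T_{t'}/N-t'$ is a centred L\'evy process with variance $2t'/\kappa$, and its value at
$t(u)$ is $a\bar\xi$. Let $\eta_N$ be the value of $\bar\xi$ for $u=0$. By Doob's inequality,
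\[
\big(T_{t(u)}/N-t(u)\big)/n-\gamma\eta_N\longrightarrow0
\]
in probability, uniformly for $u$ in compact sets. In particular, (\ref{localtime}) remains true with
$\eta_N$ in place of $\bar\xi$. Since $\{U=\emptyset\}=\{u_N\le u\}$, this means that
\[
(u_N,\eta_N)\Longrightarrow(\mathfrak G_1+\log(c_1Z)-\gamma\eta,\ \eta),
\]
with $\mathfrak G_1$ standard Gumbel and independent of $(Z,\eta)$. Consequently,
\[
\frac{\tau^c}{Nn}-n+\log n=u_N+\gamma\eta_N+o_{\pp}(1)\Longrightarrow\mathfrak G_1+\log(c_1Z).
\]
By Fact \ref{fact}, $\log(c_1Z)=C_p+\mathfrak G_2$ for a constant $C_p$.

Finally, $\vartheta\tau^c$ can be realised as a sum of $\tau_N$ standard exponential variables which are
independent of each other and of $\tau_N$. As $\tau_N\ge N-1$, we get
$\vartheta\tau^c-\tau_N=O_{\pp}(\sqrt{\tau_N})=o_{\pp}(Nn)$. This proves the convergence.
The distribution function is
$\int_0^\infty\exp(-y-e^{-x}/y)\,\dd y=2e^{-x/2}{\rm K}_1(2e^{-x/2})$.
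\end{proof}

\begin{proof}[Proof of \textbf{Corollary \ref{cyl}}]
Let $p$ be the law of the position at which simple random walk on $\Z^2$ first returns to the
horizontal axis. The bounded harmonic extension of $e^{{\rm i}\theta x}$ off this axis is
$e^{{\rm i}\theta x}r^{|y|}$, where $r\in(0,1]$ solves $r+1/r=4-2\cos\theta$.
Conditioning on the first step,
\[
\hat p(\theta)=(\cos\theta+r)/2=1-|\sin(\theta/2)|\,\sqrt{(3-\cos\theta)/2}.
\]
The Fourier coefficients of $-|\sin(\theta/2)|$ are $2/(\pi(4x^2-1))$. The last factor is analytic,
and equals one at $\theta=0$. So (\ref{ass}) holds with $c_*=1/(2\pi)$, and Theorem \ref{main} applies.
\end{proof}

\section{Discussion of the Assumptions}
Condition (\ref{ass}) is used in three places. Its lower bound lets us split off a uniform jump,
which provides the state $\partial$. Its two-sided bound controls exit times and overshoots in Lemma A.2.
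The error term makes $G(0,0)-\log N$ converge. By (\ref{first}), this difference enters the centring
additively, so we do not expect the same centring under the mere assumption $p(x)\sim c_*x^{-2}$.
Symmetry is needed for the Gaussian coupling. No monotonicity of $p$ is required,
and the walk need not be the trace of a planar one.

The auxiliary state leaves no mark on the result. Its only effect on (\ref{localtime}) is the
Gaussian variable $\eta$, and this cancels when we return to the clock of the walk.
What remains is the chaos of the field with zero average on the circle, which is exactly the case
covered by Remy's formula. The upper tail of the limit is asymptotic to $xe^{-x}$.
Hence no choice of centring and scaling makes $\tau_N$ converge to a single Gumbel variable.

Theorem \ref{main} is not a consequence of the planar theorems in \cite{LS,Zhou,DRZ2}, even for the walk in
Corollary \ref{cyl}. Those theorems describe the last points of a two-dimensional set.
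A circle has only $N$ points, and is covered when the local time per site is about half as large.
Nor can the theorem be read off from the maximum of the Gaussian field $\psi$.
That comparison would suggest the correction $\frac32\log\log N$ in place of $\log\log N$.

Two things are not claimed. We have no closed formula for $C_p$, which involves the limit $h_*$ from
Lemma \ref{linear}. And we prove convergence in law only. Convergence of moments would need uniform
tail bounds in addition.

\section*{Appendix}
{\bf Lemma A.1.} {\it We have $G(x,y)=\sum_{m\in\Z_N}g_me^{2\pi{\rm i}m(x-y)/N}$, where $g_0=1/\kappa$ and
\[
g_m=\frac{1+O((|m|/N)^\delta)}{2|m|},\quad m\ne0.
\]
Moreover $G(x,y)=n-\log(1+|x-y|)+O(1)$, the difference $G(0,0)-n$ converges to a constant $g_*$,
and $G(0,0)-G(0,y)\ge1/(2\vartheta)$ for $y\ne0$.}
\begin{proof}
The negative generator of the killed chain has the eigenvalue $\kappa/N$ for $m=0$, and
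$\vartheta(1-\hat p(2\pi m/N))$ otherwise. The number $Ng_m$ is the reciprocal of this eigenvalue.
For $|\theta|\le\pi$, we have $\sum_{x\ne0}(1-\cos x\theta)/x^2=\pi|\theta|-\theta^2/2$. So (\ref{ass}) gives
\[
\vartheta(1-\hat p(\theta))=|\theta|/\pi+O(|\theta|^{1+\delta}).
\]
Also $\hat p(\theta)<1$ for $0<|\theta|\le\pi$, because $p(x)>0$ for all large $x$.
Thus $g_m=1/(2|m|)+r(2\pi m/N)/N$, where $r$ is continuous away from zero, and
$|r(\theta)|\le C|\theta|^{\delta-1}$. The contribution of $r$ to $G$ is bounded,
and on the diagonal it is a convergent Riemann sum. Summation by parts gives
\[
\sum_{1\le m\le N/2}\frac{\cos(2\pi mx/N)}m=n-\log(1+|x|)+O(1),
\]
and for $x=0$ the error term converges. The last claim follows from $g_m\ge1/(2\vartheta N)$, $m\neq0$.
\end{proof}

Let $j$ and $\Delta$ exceed a large constant, with $j+\Delta\le n-3$. Put $D=\{|x|\le e^j\}$ and
$O=\{|y|>e^{j+\Delta}\}\cup\{\partial\}$. Let $\tilde q$ be the jump rates of the trace on $D\cup O$,
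which are again symmetric. Let $\Gamma$ be the Green function of the chain killed in $O$.
For $x\in D$ and $y\in O$, define
\[
e(x)=\sum_{y'\in O}\tilde q(x,y'),\qquad e(y)=\sum_{x'\in D}\tilde q(x',y),\qquad\cC=\sum_{x\in D}e(x).
\]

\noindent
{\bf Lemma A.2.} {\it For $x,x'\in D$, we have $\Gamma(x,x')=j+\Delta-\log(1+|x-x'|)+O(1)$. Furthermore,
\[
\sum_{x\in D}e(x)\Gamma(x,x')=1,\qquad\frac1\cC=\Delta+O(1),\qquad
\sum_{x\in D,\,y\in O}\Big|\tilde q(x,y)-\frac{e(x)e(y)}\cC\Big|\le Ce^{-\Delta/9}.
\]}
\begin{proof}
Set $|\partial|=N$, and let $C\le r\le N/8$. The chain leaves $[-r,r]$ at rate at least $c/r$ from
every point, so its mean exit time is at most $Cr$. For $2r\le r'\le N$, it jumps from $[-r,r]$ to
$\{|y|>r'\}$ at rate at most $C/r'$. Hence, from any starting point in $[-r,r]$,
\begin{equation}\tag{A.1}\label{overshoot}
Q_x(\mbox{the exit position }y\mbox{ from }[-r,r]\mbox{ satisfies }|y|>r')\le Cr/r'.
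\end{equation}
Let $R=e^{j+\Delta}$, and let $\omega(v,\cdot)$ be the hitting distribution of $O$ from $v$.
By (\ref{overshoot}), the mean of $\log(|y|/R)$ under $\omega(x,\cdot)$ is bounded. Since
$\Gamma(x,x')=G(x,x')-\sum_y\omega(x,y)G(y,x')$, with $G(\partial,\cdot)=0$, Lemma A.1 gives the first claim.

The second claim says that the trace, started at $x'$, enters $O$ with probability one.
Averaging it over $x'\in D$, and using the first claim, gives the third.

For the last claim, we first show that
\begin{equation}\tag{A.2}\label{holder}
\|\omega(v,\cdot)-\omega(0,\cdot)\|_1\le C(d/R)^{1/3},\quad|v|\le d,\quad1\le d\le R/2.
\end{equation}
Let $P_T$ be the transition kernel of the rate-$\vartheta$ walk on $\Z$. Separate the jumps larger
than $r$, and apply Doob's inequality to the rest. This shows that the walk moves a distance $r$ by
time $T$ with probability at most $CT/r$. By Plancherel's formula and $1-\hat p(\theta)\ge c|\theta|$,
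\[
\|P_T(v,\cdot)-P_T(0,\cdot)\|_2^2\le Cd^2/T^3.
\]
Use Cauchy--Schwarz on $[-2T^2/d,2T^2/d]$, and the tail bound outside. For $T\ge d$, this bounds the
$\ell^1$-distance by $C\sqrt{d/T}$. Our chain agrees with the wrapped walk until it enters $O$,
and it enters $O$ by time $T$ with probability at most $CT/R$. By the Markov property, the left-hand
side of (\ref{holder}) is at most $C\sqrt{d/T}+CT/R$. Choosing $T=d^{1/3}R^{2/3}$ proves (\ref{holder}).

Now define $O_1,\tilde q_1,e_1,\cC_1,\Gamma_1$ with $\Delta/3$ in place of $\Delta$, so that $\cC_1\le1$.
Let $d=e^{j+2\Delta/3}$. Decomposing at the first visit to $O_1$,
\[
\tilde q(x,y)=\sum_{v\in O_1}\tilde q_1(x,v)\,\omega^D(v,y),
\]
where $\omega^D(v,y)$ is the probability of entering $O$ at $y$ before visiting $D$.
Write $\omega^D(v,O)$ for its total mass. For $|v|\le d$, the strong Markov property at the hitting time
of $D$, and (\ref{holder}), give
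\[
\|\omega^D(v,\cdot)-\omega^D(v,O)\,\omega(0,\cdot)\|_1\le Ce^{-\Delta/9}.
\]
From $x\in D$, the chain enters $O_1$ at $v$ with probability $\sum_{x'\in D}\Gamma_1(x,x')\tilde q_1(x',v)$.
Multiply by $e_1(x)$, and sum over $x\in D$ and $|v|>d$. The second claim and (\ref{overshoot}) yield
\[
\sum_{x'\in D,\,|v|>d}\tilde q_1(x',v)\le C\,\cC_1e^{-\Delta/3}.
\]
Since $e(x)=\sum_v\tilde q_1(x,v)\,\omega^D(v,O)$, the last two bounds imply
\[
\sum_{x\in D,\,y\in O}|\tilde q(x,y)-e(x)\,\omega(0,y)|\le Ce^{-\Delta/9}.
\]
Summing over $x$ inside the modulus shows that $\sum_y|e(y)-\cC\,\omega(0,y)|\le Ce^{-\Delta/9}$, too.
The triangle inequality completes the proof.
\end{proof}

\end{document}
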